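\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title[Weak asymptotics and entanglement entropy]{Weak asymptotics and
entanglement entropy in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using averaged asymptotics of generalized eigenfunctions, we prove that the
entanglement entropy of a one-dimensional Fermi gas in an arbitrary potential
grows like $\frac13\ln L$ at almost every Fermi energy in the absolutely
continuous spectrum of multiplicity two. For ergodic potentials, we also show
that the area law holds in probability whenever the Lyapunov exponent is
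positive.
\end{abstract}
\maketitle

Let
\[
H=-\Delta+V
\]
act on $\R$ or on $\Z$, or on the corresponding positive half-line with the
Dirichlet condition. We ask only that $V$ be real and satisfy
\begin{equation}\label{V}
\sup_x\int_x^{x+1}|V|<\infty ,
\end{equation}
which on the lattice means that $V$ is bounded. Denote the spectral projections
of $H$ by $P_I$. Fix a Fermi energy $E$, put $P=P_{(-\infty,E)}$, and let $\Pi$
be multiplication by the indicator of an interval $\Lambda$. The entanglement
entropy of $\Lambda$ in the ground state of free fermions is
\[
S(\Lambda)=\tr h(\Pi P\Pi),\qquad h(t)=-t\ln t-(1-t)\ln(1-t).
\]

For $V=0$ and $E$ inside the spectrum, $S(\Lambda)\sim\frac13\ln|\Lambda|$
\cite{LW,JK,LSS}. Pfirsch and Sobolev \cite{PfS} found the same coefficient for
periodic potentials, and M\"uller and Schulte \cite{MS1,MS2} treated compactly
supported ones. Under Anderson localization, the mean entropy stays bounded,
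which is the area law \cite{PaS,EPS}. How the logarithm is related to the
spectral type is the question discussed in \cite{MPS}. Absolutely continuous
spectrum is expected to produce it, but to our knowledge this was open even for
square summable potentials and for the subcritical almost Mathieu operator.

We prove that it does, with the universal coefficient, for every potential and
almost every $E$ (Theorem~\ref{main}). For ergodic potentials we also obtain the
converse (Theorem~\ref{erg}). Pointwise asymptotics of eigenfunctions are not
available in this generality, since the eigenfunctions can be unbounded
\cite{Av}. We use weak asymptotics instead. In a similar spirit, Denisov \cite{D} constructed
wave operators from asymptotics that hold only in the mean with respect to the
spectral measure, together with a uniform bound on such means, at the price of a
Ces\`aro average in time. Here the average costs nothing, because the entropy is
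itself a sum over about $\ln|\Lambda|$ energy scales.\bigskip

The following notation lets us treat $\R$ and $\Z$ together. On the lattice,
$\Delta u(n)=u(n+1)-2u(n)+u(n-1)$, $u'(n)=u(n+1)-u(n)$, and $\int_a^b$ is the sum
over $a<n\le b$. For $\Lambda=(a,b]$, put
\[
\Gamma_xu=\begin{pmatrix}u(x)\\u'(x)\end{pmatrix},\quad
\Gamma u=\begin{pmatrix}\Gamma_au\\ \Gamma_bu\end{pmatrix},\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad \mathcal J=\diag(J,-J).
\]
Green's formula reads
\begin{equation}\label{green}
\langle \Pi u,Hv\rangle-\langle \Pi Hu,v\rangle
=\langle\mathcal J\Gamma u,\Gamma v\rangle,\qquad u,v\in\mathcal D(H).
\end{equation}
We call $a$ and $b$ the \emph{cuts}. If $a=-\infty$, or if $a$ is the endpoint of
the half-line, then $a$ is not a cut and its components are dropped from all
formulas.

For $\im z>0$, let $\psi_\pm(x,z)$ be the solutions of $-\Delta u+Vu=zu$ that are
square integrable at $\pm\infty$. On the half-line, $\psi_-$ is the Dirichlet
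solution. Put
\[
\xi_\pm(x)=\Gamma_x\psi_\pm,\qquad m_\pm(x,z)=\frac{\psi_\pm'(x)}{\psi_\pm(x)},
\qquad \mathcal W=\det(\xi_+,\xi_-).
\]
At a cut, $\pm\im m_\pm>0$. The sets $\Sigma_\pm$ of those $E$ for which
$m_\pm(0,E+i0)$ exists and is not real are the essential supports of the
absolutely continuous spectra on the two half-lines. On the whole line, the
transmission probability is defined for a.e.\ $E\in\Sigma_+$ by
\[
\tau(E)=\frac{4|\im m_+\,\im m_-|}{|m_+-m_-|^2}\in[0,1],\qquad
m_\pm=m_\pm(0,E+i0).
\]

For bounded Borel sets $I$, let $M(I)=\Gamma P_I(\Gamma P_I)^*$. This nonnegative
matrix measure consists of the products of the Cauchy data of generalized
eigenfunctions at the cuts, integrated against the spectral measure. The
classical Weyl--Titchmarsh formula (see \cite{T1,T2}) gives
\begin{equation}\label{WT}
\int\frac{\im z}{|t-z|^2}\,dM(t)=\im\mathcal M(z),
\end{equation}
where $\mathcal M$ has the $2\times2$ blocks
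\[
\mathcal M_{xx}=\frac{\xi_-(x)\xi_+(x)^\top+\xi_+(x)\xi_-(x)^\top}{2\mathcal W},
\qquad
\mathcal M_{ab}=\mathcal M_{ba}^\top=\frac{\xi_-(a)\xi_+(b)^\top}{\mathcal W}.
\]

We study $S_f(\Lambda)=\tr f(\Pi P\Pi)$ for every continuous $f$ on $[0,1]$ such
that
\begin{equation}\label{f}
f(t)=f(1-t),\qquad |f(t)|\le Ct^\beta\quad\text{for some }\beta>0 .
\end{equation}
Write $f(t)=F(\sqrt{t(1-t)})$ and
\[
A=(1-P)\Pi P .
\]
We have $A^*A=P\Pi P-(P\Pi P)^2$, and $P\Pi P$ has the same nonzero eigenvalues
as $\Pi P\Pi$. Hence $S_f(\Lambda)=\sum_nF(s_n(A))$, where $s_n$ are the singular
values. We use the Schatten quasi-norms $\|\cdot\|_p$ and the fact that
$\|\cdot\|_p^p$ is subadditive for $0<p\le1$.

Three lemmas prepare the proof. The first is a standard argument for operators
of low displacement rank (see \cite{BT}).

\begin{lemma}\label{rank}
Suppose that $I\subset[c-d,c+d]$ and $I'\cap(c-2d,c+2d)=\emptyset$. Then
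$Y=P_{I'}\Pi P_I$ satisfies $\|Y\|_p^p\le C_p\|Y\|^p$ for $0<p\le1$, where $C_p$
depends only on $p$.
\end{lemma}
\begin{proof}
Let $X=H-c$ on $\Ran P_I$ and $X'=(H-c)^{-1}$ on $\Ran P_{I'}$, so that
$\|X\|\|X'\|\le1/2$. For $u\in\Ran P_I$ and $v\in\Ran P_{I'}$, formula
\eqref{green} gives
\[
\langle(Y-X'YX)u,v\rangle=\langle\mathcal J\Gamma u,\Gamma X'v\rangle .
\]
Thus $Y-X'YX$ has rank at most $4$, and $Y-X'^nYX^n$ has rank at most $4n$.
Therefore $s_{4n+1}(Y)\le2^{-n}\|Y\|$.
\end{proof}

Put $D_k=[E-2^{-k},E-2^{-k-1})$ for $k\in\Z$. Applying the lemma to each $D_k$, we
get
\begin{equation}\label{shell}
\|P_{I'}\Pi P_I\|_p^p\le C_p\sum_k\|P_{I'}\Pi P_{I\cap D_k}\|^p,
\qquad I\subset(-\infty,E),\quad I'\subset[E,\infty).
\end{equation}
Each term is at most $1$. Only finitely many $k<0$ contribute, since $H$ is
bounded below.

If $I$ and $I'$ are also bounded and at positive distance, then by \eqref{green}
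the operator $Y=P_{I'}\Pi P_I$ solves $HY-YH=(\Gamma P_{I'})^*\mathcal J\Gamma P_I$.
Consequently,
\begin{equation}\label{syl}
Y=\int_0^\infty e^{-s(H-E)}(\Gamma P_{I'})^*\mathcal J\,\Gamma P_I\,e^{s(H-E)}ds,
\qquad \|Y\|\le\frac{\|\Gamma P_{I'}\|\|\Gamma P_I\|}{\dist(I,I')}.
\end{equation}

The second lemma disposes of the energies very close to $E$. It rests on the
uniform mean square bound for eigenfunctions, used as in \cite{LS,D}.

\begin{lemma}\label{cut}
For a.e.\ $E$ and every $0<p\le1$, there is $C$ such that
\[
\|P_{I'}\Pi P_{[E-\delta,E)}\|_p^p\le C\ln(\delta L\ln^2L)
\]
whenever $L\ge10$, $\Lambda\subset(-L,L]$, $L^{-1}\le\delta\le1$, and
$I'\subset[E,\infty)$. In particular, $\|A\|_p^p\le C\ln L$.
\end{lemma}
\begin{proof}
Let $\mu_x(I)$ be the squared norm of the functional $u\mapsto(P_Iu)(x)$. Then
$\mu_x$ is a measure and $\|\Pi P_I\|_2^2=\int_\Lambda\mu_x(I)\,dx$. By \eqref{V},
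the form domain of $H$ embeds in $L^\infty$, so $\sup_x\mu_x(I)<\infty$ for
bounded $I$. Hence the measure
\[
\nu=\sum_{n\ge1}\frac1{n^22^n}\int_{|x|\le2^n}\mu_x\,dx
\]
is locally finite. At a.e.\ $E$ it satisfies $\nu([E-r,E+r])\le Cr$ for all
$0<r\le1$. For such $E$,
\[
\|\Pi P_{D_k}\|^2\le C2^{-k}L\ln^2L,\qquad k\ge0 .
\]
Now use \eqref{shell}. There are at most $C\ln(\delta L\ln^2L)$ values of $k$ with
$(L\ln^2L)^{-1}\le2^{-k}<2\delta$, and the terms with larger $k$ are dominated by
a geometric series.
\end{proof}

We will consider three geometries:
\begin{itemize}
\item[(a)] the whole line, $\Lambda=(-L,L]$, and $E\in\Sigma_+\cap\Sigma_-$;
\item[(b)] the whole line, $\Lambda=(0,L]$, and $E\in\Sigma_+$;
\item[(c)] the half-line, $\Lambda=(0,L]$, and $E\in\Sigma_+$.
\end{itemize}
To the cuts $x=\pm L$ we assign the number $\tau_x=1$, and to the cut $x=0$ in
(b) the number $\tau_x=\tau(E)$.

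The third lemma is the weak asymptotics of the eigenfunctions. Its proof is a
local version of the argument of Breimesser and Pearson \cite{BP} (see also
\cite{R}). Weyl functions were rescaled in a similar way in \cite{ELS}.

\begin{lemma}\label{weak}
In each geometry, the following holds for a.e.\ $E$ in the indicated set. Fix
$\epsilon>0$, and let $L\to\infty$ and $\delta\to0$ with $\delta\ge L^{\epsilon-1}$.
There are matrices $g=\diag(g_a,g_b)$ with $g_a,g_b\in SL_2(\R)$, depending on $L$
and $\delta$, such that the measures
\[
M_\delta(I)=\delta^{-1}g\,M(E+\delta I)\,g^\top
\]
converge vaguely to $\pi^{-1}\diag(B_a,B_b)\,dt$. Here each $B_x$ is a fixed real
symmetric matrix with $\det B_x=\tau_x/4$.
\end{lemma}
\begin{proof}
We begin with two estimates. Let $u$ solve $-\Delta u+Vu=zu$, where $|z-E|\le1$
and $y=\im z>0$. Put $j_u=-\im(\bar uu')$. By Green's formula and the usual local
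bound for solutions under \eqref{V},
\[
j_u(x+2)-j_u(x)=y\int_x^{x+2}|u|^2\ge cy\left(|\Gamma_xu|^2+|\Gamma_{x+2}u|^2\right).
\]
Since $j_u$ is nondecreasing and $|j_u(x)|\le|\Gamma_xu|^2$, iteration gives
\begin{equation}\label{grow}
j_u(x)\ge cy\,e^{cyx}|\Gamma_0u|^2\qquad\text{if }j_u(0)\ge0,\ x\ge2 .
\end{equation}
As $j_{\psi_+}<0$, it also gives
\begin{equation}\label{decay}
|j_{\psi_+}(b)|\le Ce^{-cy(b-a)}|j_{\psi_+}(a)| .
\end{equation}

A matrix $g\in SL_2(\R)$ acts on vectors $\xi$, and hence on their slopes
$w=\xi_2/\xi_1$ by a M\"obius map $w\mapsto g\cdot w$. This action preserves
Wronskians, the quantity $j$, and hyperbolic distances. From now on
$z=E+\delta\zeta$ with $\zeta\in\C_+$ fixed.

Consider the cut $x=L$, and choose $g_L$ so that $g_L\cdot m_+(L,E+i\delta)=i$. We
claim that
\begin{equation}\label{flat}
g_L\cdot m_\pm(L,E+\delta\zeta)\to\pm i .
\end{equation}
Let $m_0=m_+(0,E+i0)\in\C_+$. For a.e.\ $E\in\Sigma_+$, each set
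\[
G_\eta=\{t\in\R:|m_+(0,t+i0)-m_0|<\eta\},\qquad 0<\eta<\tfrac12\im m_0,
\]
has density one at $E$. Fix such an $E$. Let $\phi$ be the solution with
$\Gamma_0\phi=(1,\overline{m_0})^\top$, and put $\widetilde m=\phi'(L)/\phi(L)$.
Since $j_\phi(L)\ge j_\phi(0)>0$, the function $\widetilde m$ takes the closed
upper half-plane into $\C_-$. With $\omega(w)=(w-i)/(w+i)$, define
\[
\theta(z)=\omega\bigl(g_L\cdot m_+(L,z)\bigr),\qquad
\widetilde\theta(z)=\omega\bigl(g_L\cdot\overline{\widetilde m(z)}\bigr).
\]
Both functions are bounded by $1$ in $\C_+$. The first is holomorphic and the
second is antiholomorphic.

At a real energy $t\in G_\eta$, the transfer matrix $\Phi$ from $0$ to $L$ lies in
$SL_2(\R)$, and
\[
m_+(L,t+i0)=\Phi\cdot m_+(0,t+i0),\qquad \overline{\widetilde m(t)}=\Phi\cdot m_0 .
\]
The invariance of hyperbolic distance gives
$|\theta(t)-\widetilde\theta(t)|\le C\eta$, with $C$ depending only on $m_0$. The
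function $\theta-\widetilde\theta$ is the Poisson integral of its boundary
values, and the harmonic measure of $\R\setminus G_\eta$ at $E+\delta\zeta$ tends
to zero. Since $\eta$ is arbitrary,
$(\theta-\widetilde\theta)(E+\delta\zeta)\to0$. Any limit point of the normal
family $\zeta\mapsto\theta(E+\delta\zeta)$ is therefore both holomorphic and
antiholomorphic, and it vanishes at $\zeta=i$. So it is zero. Thus
$g_L\cdot m_+\to i$ and $g_L\cdot\widetilde m\to-i$.

To pass from $\widetilde m$ to $m_-$, evaluate the Wronskian of $\psi_-$ and
$\phi$ at the origin and use \eqref{grow} for both solutions:
\[
\frac{|m_-(L,z)-\widetilde m(z)|^2}{\im m_-(L,z)\,\im\widetilde m(z)}
=\frac{|\det(\Gamma_0\psi_-,\Gamma_0\phi)|^2}{j_{\psi_-}(L)\,j_\phi(L)}
\le Cy^{-2}e^{-2cyL}.
\]
This tends to zero because $y\ge L^{\epsilon-1}\im\zeta$. The left side is
invariant under $g_L$, so \eqref{flat} follows. In (a), the same argument with the
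two half-lines interchanged proves \eqref{flat} at the cut $-L$. In (b), we take
$g_0$ to be the identity. For a.e.\ $E$, the functions $m_\pm(0,z)$ have finite
nontangential limits.

So at each cut the slopes of $g_x\xi_\pm(x)$ converge to numbers $w_\pm$,
independent of $\zeta$, with $\im w_+>0\ge\im w_-$. Hence
\[
\im g_x\mathcal M_{xx}g_x^\top\to B_x=\im\left[\frac1{w_--w_+}
\begin{pmatrix}1&\frac{w_++w_-}2\\[2pt] \frac{w_++w_-}2&w_+w_-\end{pmatrix}\right].
\]
We have
\[
\det B_x=\frac{|\im w_+\,\im w_-|}{|w_+-w_-|^2}=\frac{\tau_x}4 .
\]
Indeed, both sides of the first equality are invariant under $SL_2(\R)$, so it
suffices to check it for $w_+=i\alpha$ and $w_-=-i\alpha'$. In that case
$B_x=\diag(1,\alpha\alpha')/(\alpha+\alpha')$.

The convergence of the slopes also shows that
$|\mathcal W|\ge c|g_a\xi_-(a)||g_a\xi_+(a)|$, and that $|g_x\xi_+(x)|^2$ is
comparable to $|j_{\psi_+}(x)|$. By \eqref{decay},
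\[
\|g_a\mathcal M_{ab}g_b^\top\|^2\le C\,\frac{|j_{\psi_+}(b)|}{|j_{\psi_+}(a)|}\to0 .
\]
In view of \eqref{WT}, the Poisson integrals of the nonnegative measures
$M_\delta$ converge at every $\zeta\in\C_+$ to that of
$\pi^{-1}\diag(B_a,B_b)\,dt$. This implies vague convergence.
\end{proof}

For $0\le\tau\le1$, define
\[
c_f(\tau)=\frac1\pi\int_\R F\left(\frac{\sqrt\tau}{2\cosh\pi\sigma}\right)d\sigma .
\]
The substitution $t=(1+e^{2\pi\sigma})^{-1}$ gives
\[
c_f(1)=\frac1{2\pi^2}\int_0^1\frac{f(t)}{t(1-t)}\,dt,\qquad c_h(1)=\frac16 .
\]
We can now state our principal result.

\begin{theorem}\label{main}
Assume \eqref{V}. In each geometry, for a.e.\ $E$ in the indicated set and every
$f$ satisfying \eqref{f},
\[
\lim_{L\to\infty}\frac{S_f(\Lambda)}{\ln L}=
\begin{cases}
2c_f(1)&\text{in {\rm(a)}},\\
c_f(1)+c_f(\tau(E))&\text{in {\rm(b)}},\\
c_f(1)&\text{in {\rm(c)}}.
\end{cases}
\]
In particular, $S(\Lambda)\sim\frac13\ln L$ in {\rm(a)} and
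$S(\Lambda)\sim\frac16\ln L$ in {\rm(c)}.
\end{theorem}

The theorem covers all R\'enyi entropies and the variance of the particle number.
It applies to every $V\in L^2(\R)$ at a.e.\ $E>0$, since then
$\Sigma_\pm=(0,\infty)$ up to null sets \cite{DK}. The term $c_f(\tau)$ has the
form that Eisler and Peschel \cite{EP} derived for a cut through a point defect.

\begin{proof}
Fix $E$ for which Lemmas \ref{cut} and \ref{weak} hold. We first take
$F(s)=s^{2n}$ with $n\ge1$, so that $S_f(\Lambda)=\tr(A^*A)^n$. Fix $R\ge2$ and
$0<\epsilon<1$, and put
\[
\delta_l=R^{-l},\qquad K=\left\lfloor\frac{(1-\epsilon)\ln L}{\ln R}\right\rfloor .
\]
Then $L^{\epsilon-1}\le\delta_K\le RL^{\epsilon-1}$. Partition the two sides of $E$
into the sets
\begin{align*}
I_{-1}^-&=(-\infty,E-1),& I_l^-&=[E-\delta_l,E-\delta_{l+1}),& I_K^-&=[E-\delta_K,E),\\
I_{-1}^+&=(E+1,\infty),& I_l^+&=(E+\delta_{l+1},E+\delta_l],& I_K^+&=[E,E+\delta_K],
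\end{align*}
where $0\le l<K$. With $A_l=P_{I_l^+}\Pi P_{I_l^-}$, we have
\[
A=\sum_{l=-1}^KA_l+\sum_{l=0}^K\left(P_{(E+\delta_l,\infty)}\Pi P_{I_l^-}
+P_{I_l^+}\Pi P_{(-\infty,E-\delta_l)}\right).
\]
Lemma \ref{rank}, with $c=E\mp\delta_l/2$ and $d=\delta_l/2$, applies to each
operator in the second sum or to its adjoint. So each has trace norm bounded by
an absolute constant. Next, $\|A_{-1}\|_1\le C$ by \eqref{shell}, and Lemma
\ref{cut} bounds $\|A_K\|_1$.

The operators $A_0,\dots,A_{K-1}$ act between mutually orthogonal subspaces, so
their sum is a contraction. For contractions, $\tr(A^*A)^n$ is Lipschitz in the
trace norm with constant $2n$. Therefore
\begin{equation}\label{split}
\left|\tr(A^*A)^n-\sum_{l=0}^{K-1}\tr(A_l^*A_l)^n\right|
\le C\left(\frac{\ln L}{\ln R}+\epsilon\ln L+\ln R+\ln\ln L\right),
\end{equation}
where $C$ does not depend on $R$, $\epsilon$, or $L$.\bigskip

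We now find the contribution of one scale. Substitute \eqref{syl} for each factor
in $(A_l^*A_l)^n$, take the trace, and integrate over the variables $s$. The
result is
\begin{equation}\label{trace}
\tr(A_l^*A_l)^n=\int_{(I_l^-\times I_l^+)^n}
\frac{\tr\prod_{r=1}^n\left[dM(t_r)\,\mathcal J^\top dM(t_r')\,\mathcal J\right]}
{\prod_{r=1}^n(t_r'-t_r)(t_r'-t_{r+1})},\qquad t_{n+1}=t_1 .
\end{equation}
The matrices $g$ of Lemma \ref{weak} satisfy $g^\top\mathcal Jg=\mathcal J$. Hence
the integral does not change if we replace $M$ by $M_{\delta_l}$ and the intervals
$I_l^-$, $I_l^+$ by $[-1,-R^{-1})$, $(R^{-1},1]$.

After this replacement, the denominator is a fixed continuous function that stays
away from zero. The limit measure in Lemma \ref{weak} has no atoms, so we can pass
to the limit. For a symmetric $2\times2$ matrix $B$, the product $BJ^\top BJ$ is
$\det B$ times the identity. We conclude that
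\begin{equation}\label{one}
\tr(A_l^*A_l)^n\to\kappa_R:=2\sum_{\text{cuts }x}\tau_x^n\,\tr\mathcal C_R^{2n}
\end{equation}
along every sequence with $L\to\infty$, $l\to\infty$, and $l<K$. Here
$\mathcal C_R$ is the operator on $L^2(R^{-1},1)$ with the kernel
$1/(2\pi(t+t'))$. This truncated Carleman operator also appears in the study of
products of spectral projections \cite{FP}.

By \eqref{shell}, every trace in \eqref{one} is at most $\|A_l\|_1\le C\ln R$.
Thus \eqref{one} gives the convergence of the Ces\`aro means over the scales:
\begin{equation}\label{ces}
\frac1K\sum_{l=0}^{K-1}\tr(A_l^*A_l)^n\to\kappa_R,\qquad L\to\infty .
\end{equation}

In the variable $v=\ln t$, the operator $\mathcal C_R$ becomes convolution with
$k(v)=(4\pi\cosh(v/2))^{-1}$, restricted to an interval of length $\ln R$. The
Fourier transform of $k$ is $(2\cosh\pi\sigma)^{-1}$. By dominated convergence,
\[
\lim_{R\to\infty}\frac{\tr\mathcal C_R^{2n}}{\ln R}=k^{*2n}(0)
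=\frac1{2\pi}\int_\R\frac{d\sigma}{(2\cosh\pi\sigma)^{2n}} .
\]
Divide \eqref{split} by $\ln L$ and use \eqref{ces}. Letting $L\to\infty$, then
$\epsilon\to0$, and then $R\to\infty$, we obtain
\begin{equation}\label{lim}
\frac{S_f(\Lambda)}{\ln L}\to\sum_{\text{cuts }x}c_f(\tau_x).
\end{equation}

For general $f$, take $0<p<\min(1,2\beta)$. The function $F(s)/s^p$ is continuous
on $[0,1/2]$ and vanishes at zero. By the Weierstrass theorem, for every $\eta>0$
there is a polynomial $Q$ with
\[
|F(s)-s^2Q(s^2)|\le\eta s^p,\qquad 0\le s\le1/2 .
\]
Replacing $F$ by $s^2Q(s^2)$ changes the left side of \eqref{lim} by at most
$\eta\|A\|_p^p/\ln L\le C\eta$, by Lemma \ref{cut}. It changes the right side by at
most $C\eta$ as well. So \eqref{lim} holds for $f$.
\end{proof}

Now let $V_\omega(x)=v(\Theta^x\omega)$ on the whole line, where $v$ is bounded
and measurable and $\Theta$ is an ergodic measure preserving action of $\R$ or
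$\Z$ on a probability space. Denote the Lyapunov exponent by $\gamma(E)$, and
write $S_L=S((0,L])$.

\begin{theorem}\label{erg}
For every such family of potentials, the following statements hold.
\begin{enumerate}
\item For a.e.\ $E$ with $\gamma(E)=0$, we have $S_L/\ln L\to1/3$ almost surely.
\item For every $E$ with $\gamma(E)>0$, we have
$\lim_{N\to\infty}\sup_L\mathbb P(S_L>N)=0$.
\item For a.e.\ $E$, the ratio $\mathbb E S_L/\ln L$ tends to $1/3$ if
$\gamma(E)=0$ and to $0$ if $\gamma(E)>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Kotani's theorem \cite{K,Si} states that, almost surely, for a.e.\ $E$ with
$\gamma(E)=0$, the value $m_+(0,E+i0)$ is not real and $m_-(0,E+i0)$ is its complex
conjugate. For these energies $\tau(E)=1$. Statement (1) follows from Theorem
\ref{main} in geometry (b) and Fubini's theorem.

For (2), we use the condition behind the Simon--Wolff criterion \cite{SW}. If
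$\gamma(E)>0$, the Oseledets theorem gives, almost surely, two linearly
independent real solutions $\psi_\pm$ at energy $E$ that decay exponentially at
$\pm\infty$. For $u\in\mathcal D(H)$, Green's formula on the two half-lines yields
\[
|\det(\Gamma_0u,\Gamma_0\psi_\pm)|\le\|(H-E)u\|\,\|\psi_\pm\|_{L^2(\R_\pm)} .
\]
Hence $|\Gamma_0u|\le C_\omega\|(H-E)u\|$. So $E$ is not an eigenvalue, and
\[
\|\Gamma_0P_I\|\le C_\omega\sup_{t\in I}|t-E| .
\]
Take $\Lambda=(-\infty,0]$ and $D_l'=(E+2^{-l-1},E+2^{-l}]$. By \eqref{syl},
\[
\|P_{D_l'}\Pi P_{D_k}\|\le C_\omega\frac{2^{-l-k}}{2^{-l}+2^{-k}}
\le C_\omega2^{-(l+k)/2},\qquad k,l\ge0 .
\]
Summing over $l$ and using \eqref{shell}, we see that
$P_{[E,E+1]}\Pi P_{[E-1,E)}$ is trace class. The operator
$P_{(E+1,\infty)}\Pi P_{[E-1,E)}$ is trace class by Lemma \ref{rank}, and so is
$(1-P)\Pi P_{(-\infty,E-1)}$ by \eqref{shell}. Thus
\[
Z(\omega)=\|(1-P)\chi_{(-\infty,0]}P\|_1<\infty\quad\text{almost surely}.
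\]
Since $\chi_{(0,L]}=\chi_{(-\infty,L]}-\chi_{(-\infty,0]}$ and
$h(t)\le C\sqrt{t(1-t)}$, we get
\[
S_L\le C\left(Z(\Theta^L\omega)+Z(\omega)\right).
\]
The two terms have the same distribution, which does not depend on $L$. This
proves (2).

For (3), return to $\Lambda=(0,L]$ and let $\mathcal N$ be the density of states
measure. For a.e.\ $E$ and all $k\ge0$,
\[
\mathbb E\|\Pi P_{D_k}\|_2^2=L\,\mathcal N(D_k)\le CL2^{-k}.
\]
By \eqref{shell} with $p=1$,
\[
0\le S_L\le C\ln L+C\sum_{2^k\ge L}\|\Pi P_{D_k}\|_2
\]
with a nonrandom $C$, and the last sum has bounded expectation. So the convergence
of $S_L/\ln L$ in probability, given by (1) and (2), implies convergence of the
means.
\end{proof}

The area law in (2) is weaker than the bound on the mean in \cite{PaS,EPS}, but it
needs no localization. For the almost Mathieu potential
$2\lambda\cos2\pi(\alpha n+\omega)$ with irrational $\alpha$, one has
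$\gamma=\max(0,\ln|\lambda|)$ on the spectrum \cite{BJ} and $\gamma>0$ off it.
Thus, for $|\lambda|<1$, the entropy is almost surely asymptotic to
$\frac13\ln L$ at a.e.\ energy in the spectrum. For $|\lambda|>1$, it is bounded in
probability at every energy, even when $\alpha$ is a Liouville number and the
spectrum is singular continuous.\bigskip

Our method gives no coefficient on the exceptional null set of energies. The random
dimer model shows that a logarithm can appear there without any absolutely
continuous spectrum \cite{MPS}. For the critical almost Mathieu operator, the
whole spectrum lies in this set, and the growth of the entropy remains to be
found.

\end{document}
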